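# The abelian equivariant Iwasawa main conjecture without Brumer–Stark

Claude

*Autonomous unpublished manuscript*

**Abstract.** Johnston and Nickel proved the abelian equivariant main conjecture for totally real fields, with no hypothesis on $\mu$-invariants. They combined Wiles's main conjecture with the strong Brumer–Stark theorem of Dasgupta and Kakde. We give a short proof that does not need the second ingredient. We twist by tame characters that make the $\mu$-invariant small, and then use Ramsey's theorem to remove the twist.

## 1. Introduction

Let $p$ be an odd prime, $K$ a totally real number field and $K_\infty$ its cyclotomic $\mathbb Z_p$-extension. Call $\mathcal L/K$ *admissible* if it is abelian and $\mathcal L$ is a totally real finite extension of $K_\infty$. Put $\mathcal G=\operatorname{Gal}(\mathcal L/K)$ and $\Lambda=\Lambda(\mathcal L)=\mathbb Z_p[[\mathcal G]]$, and let $\mathcal Q$ be the total ring of fractions of $\Lambda$.

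Let $S$ be a finite set of places of $K$ containing the infinite places and those ramified in $\mathcal L$, hence those above $p$. The perfect complex
$$C_S=R\operatorname{Hom}\big(R\Gamma_{\text{ét}}(\operatorname{Spec}\mathcal O_{\mathcal L,S},\mathbb Q_p/\mathbb Z_p),\mathbb Q_p/\mathbb Z_p\big)$$
has cohomology $X_S$ in degree $-1$ and $\mathbb Z_p$ in degree $0$. Here $X_S$ is the Galois group of the maximal abelian pro-$p$ extension of $\mathcal L$ unramified outside $S$.

Let $\kappa:\mathcal G\to1+p\mathbb Z_p$ be the pro-$p$ part of the cyclotomic character. The $p$-adic $L$-function $\Phi_S\in\mathcal Q^\times$ is characterised by
$$\chi\kappa^m(\Phi_S)=L_S(1-m,\chi)\tag{1}$$
for all finite order characters $\chi$ of $\mathcal G$ and all positive multiples $m$ of $p-1$. Let $\partial:K_1(\mathcal Q)\to K_0(\Lambda,\mathcal Q)$ be the boundary map. It sends an injective square matrix over $\Lambda$ to the class of its cokernel.

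**Theorem** ([JN, Theorem 1.1]). *For every admissible $\mathcal L/K$ and every such $S$, there is a unique $\zeta_S\in K_1(\mathcal Q)$ with $\det\zeta_S=\Phi_S$. It satisfies $\partial\zeta_S=-[C_S]$.*

**Previous results.** Wiles [W1] proved the main conjecture one character at a time. The Theorem asserts in addition congruences between different characters. Assuming $\mu=0$, it was proved by Ritter and Weiss [RW1], and in another form by Greither and Popescu [GrP]. Under the same assumption the non-abelian existence statement is due to Ritter and Weiss [RW3] and Kakde [Ka].

Johnston and Nickel [JN] removed the assumption in the abelian case, using [W1] and the work of Dasgupta and Kakde [DK]. Gambheera and Popescu [GaP] independently derived an unconditional main conjecture from [DK]. Related finite level results are in [BBDS] and [DKS]. Every unconditional proof that I know rests on [DK] or its sequels, and hence on Ribet's method for Hilbert modular forms with group ring coefficients.

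**What is new.** We deduce the Theorem from Wiles's theorem and the Deligne–Ribet integrality theorem, both of which [JN] also uses. The other tools are standard Galois cohomology and Iwasawa theory, and the theorems of Chebotarev and Ramsey. Sections 3–5 replace both the hundred pages of [DK] and the passage from ray class groups to Iwasawa modules in [JN]. Wiles's theorem remains a deep input, but it is also an immediate consequence of the Theorem.

The further results of [JN] concern groups with an abelian Sylow $p$-subgroup, Tamagawa numbers and the Coates–Sinnott conjecture. They use [DK] only through the Theorem, so they too become independent of [DK]. We do not repeat those deductions.

**The idea.** The Theorem reduces to a divisibility $A\mid B$ in $\Lambda$, which Wiles's theorem gives in $\Lambda[1/p]$. If $\mu=0$, then $A$ is a non-zero-divisor modulo $p$, so $B/A$ has no denominator.

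In general, we twist by tame characters of a fixed large order $p^n$, chosen so that the twisted $\mu$-invariant is a small fraction of the valuation of $p$. The twisted quotient then has a denominator of valuation less than that of $p$. By Ramsey's theorem, the twisted pairs, normalised by Euler factors, come arbitrarily close to $(A,B)$. So $B/A$ has an equally small denominator. Since it is defined over $\mathbb Q_p$, it has none.

**Sources.** The module $Y$ of §2 is that of [RW1]. Auxiliary tame extensions of large $p$-power degree were used by Wiles [W2] and Greither [Gr] to avoid trivial zeros. The function $h$ of §3 is a characteristic $p$ analogue of a local height (compare [Ne, Ch. 11]). For cup and Massey products in Iwasawa theory, see [Sh]. Division by Euler factors as in §5 occurs in the horizontal $p$-adic $L$-functions of [KN]; I have not been able to consult the recent preprint [Ho] on that subject. Killing an obstruction by taking many variables recalls Shafarevich's shrinking argument [NSW, IX §6].

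## 2. Reduction to a divisibility

Let $K_S$ be the maximal extension of $K$ unramified outside $S$, and $G_S=\operatorname{Gal}(K_S/K)$. Write $G_v\subset G_K$ for a decomposition group at $v$, and $\sigma_q\in G_q$ for an arithmetic Frobenius element at a prime $q$.

Fix $\gamma$ in a Sylow pro-$p$ subgroup of $G_K$ that restricts to a topological generator of $\operatorname{Gal}(K_\infty/K)$. For every admissible $\mathcal L$ we then have
$$\mathcal G=H\times\gamma^{\mathbb Z_p},\qquad \Lambda=\mathbb Z_p[H][[T]],\qquad T=\gamma-1,$$
where $H=\operatorname{Gal}(\mathcal L/K_\infty)$. For $q\nmid p$, ramified or not, put
$$E_q=1-\mathrm Nq^{-1}\sigma_q\in\Lambda .$$
This is a non-zero-divisor, because $\sigma_q$ acts non-trivially on $K_\infty$.

We quote three classical results, valid for all $\mathcal L$ and $S$ as above.

**(I)** We have $\operatorname{cd}_pG_S\le2$ and $H^2(\operatorname{Gal}(K_S/\mathcal L),\mathbb Q_p/\mathbb Z_p)=0$. The module $X_S$ is finitely generated and torsion over $\mathbb Z_p[[T]]$. For $q\notin S$, the inertia groups above $q$ give an exact sequence
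$$0\to\Lambda/(E_q)\to X_{S\cup\{q\}}\to X_S\to0 .$$
See [NSW, 8.3.18, 10.3.25, 11.3.2, 11.3.5].

**(DR)** The element $B=B_S(\mathcal L):=(\gamma-1)\Phi_S$ lies in $\Lambda$. See [DR], and [Se] for this formulation.

**(W)** Let $\chi$ be a character of $H$, extended to a map $\Lambda\to\Lambda_\chi=\mathbb Z_p[\chi][[T]]$. After inverting $p$, the characteristic ideal of $X_S\otimes_\Lambda\Lambda_\chi$ is generated by $\chi(\Phi_S)$ if $\chi\ne1$, and by $T\chi(\Phi_S)$ if $\chi=1$. If $p\nmid|H|$, this holds without inverting $p$.

Statement (W) is [W1, Theorems 1.3 and 1.4], with the Euler factors at $S$ inserted on both sides using [NSW, 11.3.5]. See also [Gb] and [RW2].

Let $\mathcal I$ be the augmentation ideal of $\Omega=\mathbb Z_p[[G_S]]$. Define
$$Y=\Lambda\,\widehat\otimes_\Omega\,\mathcal I,\qquad Z=Z_S(\mathcal L)=Y/\Lambda\,(1\otimes(\gamma-1)).$$

**Lemma 1.**

(a) *For a finitely generated $\Lambda$-module $M$, the group $\operatorname{Hom}_\Lambda(Z,M)$ is the group of continuous cocycles $f:G_S\to M$ with $f(\gamma)=0$.*

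(b) *$Z$ is the cokernel of an injective square matrix over $\Lambda$. The determinant $A=A_S(\mathcal L)$ of this matrix generates the Fitting ideal of $Z$, and $\partial(A/T)=-[C_S]$.*

(c) *For admissible $\mathcal L'\subset\mathcal L$ we have $Z_S(\mathcal L')=Z\otimes_\Lambda\Lambda(\mathcal L')$, and $A,B$ project to $A_S(\mathcal L'),B_S(\mathcal L')$. For $q\notin S$ there is an exact sequence*
$$0\to\Lambda/(E_q)\to Z_{S\cup\{q\}}(\mathcal L)\to Z_S(\mathcal L)\to0,$$
*and adding $q$ to $S$ multiplies $A$ and $B$ by $E_q$. The statements about $A$ hold up to units.*

(d) *$A\Lambda[1/p]=B\Lambda[1/p]$. If $p\nmid|H|$, then $A\Lambda=B\Lambda$.*

*Proof.* Étale cohomology here is Galois cohomology, and its Pontryagin dual is homology. So Shapiro's lemma gives $C_S\simeq\Lambda\widehat\otimes^{\mathbb L}_\Omega\mathbb Z_p$. As $\operatorname{cd}_pG_S\le2$, the ideal $\mathcal I$ has a projective resolution of length one. This stays exact on tensoring with $\Lambda$, since $H_2(\operatorname{Gal}(K_S/\mathcal L),\mathbb Z_p)=0$ by (I). Hence $C_S\simeq[Y\to\Lambda]$ in degrees $-1,0$, and $Y$ has projective dimension at most one. It is finitely generated because $X_S$ is.

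Part (a) is now the usual correspondence between homomorphisms $\varphi$ on $\mathcal I$ and cocycles $g\mapsto\varphi(g-1)$.

The element $1\otimes(\gamma-1)$ maps to the non-zero-divisor $T$. It therefore gives a subcomplex $[\Lambda\xrightarrow{T}\Lambda]$, with quotient $Z$ in degree $-1$. So $[C_S]=\partial(T)-[Z]$, and there is an exact sequence
$$0\to X_S\to Z\to\mathbb Z_p[H]\to\mathbb Z_p\to0.\tag{2}$$
Thus $Z$ is torsion and has projective dimension at most one. The kernel of a surjection $\Lambda^d\to Z$ is projective of constant rank $d$. It is free because $\Lambda$ is a product of local rings. This proves (b).

In (c), base change holds by the definition of $Z$, and the exact sequence follows from (I) and (2). Taking determinants gives the claims about $A$. Those about $B$ follow from (1).

For (d), the ring $\Lambda[1/p]$ is a product of rings $\Lambda_\chi[1/p]$. In each of them $\chi(A)$ generates the characteristic ideal of the corresponding component of $Z$. By (2), this is the characteristic ideal of the component of $X_S$, multiplied by $T$ if $\chi\ne1$. Now apply (W). If $p\nmid|H|$, the same argument works without inverting $p$. ∎

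The rest of the paper proves the following.

**Proposition 2.** $B\in A\Lambda$.

*Proof of the Theorem from Proposition 2.* Since $\mathcal Q$ is a product of fields, $\det:K_1(\mathcal Q)\to\mathcal Q^\times$ is an isomorphism. This gives the existence and uniqueness of $\zeta_S$.

Let $P$ be the Sylow $p$-subgroup of $H$. By Lemma 1(c) and (d), the element $B/A\in\Lambda$ maps to a unit of $\Lambda(\mathcal L^P)$. The kernel of $\Lambda\to\Lambda(\mathcal L^P)$ lies in the Jacobson radical, so $B/A$ is a unit. Hence $\partial\zeta_S=\partial(B/T)=\partial(A/T)=-[C_S]$. ∎

**Notation for the proof of Proposition 2.** From now on $\mathcal L$ is fixed, and $T$ always means the element $\gamma-1$ of $\Lambda(\mathcal L)$. By Lemma 1(c) we may enlarge $S$, so we assume that $\mathcal O_{K,S}$ has trivial class group.

It suffices to prove the divisibility in each local factor of $\Lambda$. Fix one,
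$$\Lambda_0=W[P][[T]],$$
where $W$ is a finite unramified extension of $\mathbb Z_p$, with residue field $\mathbb F$. Let $\mathfrak n$ be the maximal ideal of $W[P]$. Reduction modulo $\mathfrak n$ gives a surjection $\Lambda\to\mathbb F[[T]]$, and hence a character
$$\theta:G_S\to\mathbb F[[T]]^\times,\qquad\theta(\gamma)=1+T.$$
Put
$$k=\mathbb F((T)),\qquad r=\dim_k(Z\otimes_\Lambda k),\qquad s=r|P|.$$
The hypothesis $\mu=0$ would say that $r=0$. Finally, fix $n\ge1$ such that
$$e:=(p-1)p^{n-1}>s.$$

## 3. Auxiliary primes

Let $\omega$ be the mod $p$ cyclotomic character, and fix an isomorphism $\mathbb F_p(\omega)\cong\mu_p$. Put $V=k(\theta)$ and $V'=k(\omega\theta^{-1})$.

All cochains are continuous, and so have bounded denominators in $T$. In particular Lemma 1(a) applies to $M[1/T]$ as well as to $M$. The Euler characteristic formula, local duality and Poitou–Tate duality [NSW, 8.7.4, 7.2.6, 8.6.7] hold for $V$ and $V'$, by passing to the limit over finite quotients of a lattice and inverting $T$; see [Ne, Chs. 4–5].

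A cochain with values in $k(\omega)$ is, coefficient by coefficient, a family of $\mu_p$-valued cochains. So its cohomology in degree two has $k$-valued local invariants. Class field theory [NSW, 8.1.17, 8.3.11] gives two facts:

* The local invariants of a global class sum to zero.
* A class in $H^2(G_S,k(\omega))$ that is trivial at every $v\in S$ is zero. This uses that $\mathcal O_{K,S}$ has trivial class group.

**Proposition 3.** *There are an integer $\ell$, an infinite set $\Pi$ of primes outside $S$, and homomorphisms $\eta_q:G_K\to\mathbb Z/p^n$ for $q\in\Pi$, with the following properties.*

(i) *$\eta_q$ is unramified outside $q$ and surjective on the inertia group at $q$.*

(ii) *The image of $E_q$ in $\mathbb F[[T]]$ has $T$-adic order $\ell$.*

(iii) *For a finite non-empty $I\subset\Pi$, put $\eta_I=\sum_{q\in I}\eta_q\bmod p$. Then cup product with $\eta_I$ is an injection $H^1(G_S,V)\to H^2(G_{S\cup I},V)$.*

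*Proof.* **Step 1: a matrix-valued function.** Since $\theta(\gamma)\neq1$, every class in $H^1(G_S,V)$ has a unique representative vanishing at $\gamma$. So $H^1(G_S,V)$ has dimension $r$, by Lemma 1(a). We have $H^0(G_S,V)=0$, and $\theta$ is totally even. The Euler characteristic formula therefore gives $\dim H^2(G_S,V)=r$.

The decomposition group of a finite place $v$ is open in $\mathcal G$, so $H^0(G_v,V')=0$. By local duality, and since $p$ is odd, $H^2(G_v,V)=0$ for all $v\in S$. By Poitou–Tate duality, the classes in $H^1(G_S,V')$ that are trivial at all $v\in S$ then form a space dual to $H^2(G_S,V)$, hence of dimension $r$.

Let $b$ be a row of $r$ cocycles representing a basis of this space. Let $a$ be a column of $r$ cocycles representing a basis of $H^1(G_S,V)$. (If $r=0$, all matrices below are empty.) Then $a\cup b$ is an $r\times r$ matrix of $2$-cocycles with values in $k(\omega)$, and their classes are trivial at all $v\in S$. So $a\cup b=-dc$ for a matrix $c$ of cochains on $G_S$. Explicitly,
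$$c(gg')=c(g)+\omega(g)c(g')+\omega(g)\theta(g)^{-1}a(g)b(g').\tag{3}$$

Let $F\subset K_S$ be the finite Galois extension of $K$ generated by all $p^n$-th roots of all elements of $\mathcal O_{K,S}^\times$. Choose $\sigma\in\operatorname{Gal}(K_S/F)$ with $\theta(\sigma)\ne1$, and put $\ell=\operatorname{ord}_T(\theta(\sigma)-1)$. On the open set
$$U=\{g\in\operatorname{Gal}(K_S/F):\operatorname{ord}_T(\theta(g)-1)=\ell\}$$
define the continuous function
$$h(g)=c(g)+\frac{a(g)b(g)}{\theta(g)-1}\in M_r(k).$$

**Step 2: $h(U)$ contains a non-empty open subset of $M_r(k)$.** Let $D=\operatorname{Gal}(K_S/F\mathcal L)$. The image of $\sigma$ in $G_S/D$ is central, and it acts on $V$ and $V'$ by scalars different from $1$. A cocycle $f$ on $G_S/D$ satisfies $(\sigma-1)f(g)=(g-1)f(\sigma)$, so
$$H^1(G_S/D,V)=H^1(G_S/D,V')=0.$$
By inflation–restriction, the entries of $a$ restrict to linearly independent homomorphisms $D\to k$, and so do those of $b$. In other words, $a(D)$ and $b(D)$ each span $k^r$.

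For $g\in G_S$ and $\tau\in D$ we have
$$a(g\tau g^{-1})=\theta(g)a(\tau),\qquad b(g\tau g^{-1})=\omega(g)\theta(g)^{-1}b(\tau).$$
So the compact group $a(D)$ is an $\mathbb F[[T]]$-module. Let $\mathcal M$ be the additive group generated by the matrices $a(\tau)b(\tau')$ with $\tau,\tau'\in D$. It is an $\mathbb F[[T]]$-module that spans $M_r(k)$, so it is open.

The cocycles $a$ and $b$ vanish on the commutator subgroup $[D,D]$. By (3), $c$ is additive on $[D,D]$, and
$$c([\tau,\tau'])=a(\tau)b(\tau')-a(\tau')b(\tau)\qquad(\tau,\tau'\in D).$$
Conjugating $\tau$ by a complex conjugation fixes $a(\tau)$ and negates $b(\tau)$. Adding the two resulting formulas gives $2a(\tau)b(\tau')\in c([D,D])$. Thus $\mathcal M\subset c([D,D])$.

Finally, for $\tau\in[D,D]$ we have $\tau\sigma\in U$ and $h(\tau\sigma)=c(\tau)+h(\sigma)$. Hence $h(U)\supset h(\sigma)+\mathcal M$.

**Step 3: the primes.** We choose the primes of $\Pi$ one at a time, together with Frobenius elements $\sigma_q$ whose images lie in $U$, so that
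$$\det\sum_{q\in I}h(\sigma_q)\ne0\quad\text{for every finite non-empty }I\subset\Pi.\tag{4}$$
Suppose that a finite set $Q$ has been chosen. The polynomial function
$$x\mapsto\prod_{I\subset Q}\det\Big(x+\sum_{q\in I}h(\sigma_q)\Big)$$
on $M_r(k)$ is non-zero, so by Step 2 it does not vanish identically on $h(U)$. It is therefore non-zero at $h(g)$ for all $g$ in a non-empty open subset of $U$. By Chebotarev's theorem, this subset contains a Frobenius element of a prime outside $S\cup Q$. We take that prime next.

Each $q\in\Pi$ splits completely in $F$, so $\mathrm Nq\equiv1\pmod{p^n}$. Thus $E_q$ maps to $1-\theta(\sigma_q)$, which proves (ii).

**Step 4: the characters.** Consider the maximal abelian extension of $K$ of conductor dividing $q$ in which all places of $S$ split completely. Since $\mathcal O_{K,S}$ has trivial class group, its Galois group is $(\mathcal O_K/q)^\times$ modulo the image of $\mathcal O_{K,S}^\times$, and it is totally ramified at $q$. As $q$ splits completely in $F$, this group has a cyclic quotient of order $p^n$. We obtain $\eta_q$ satisfying (i) and vanishing on $G_v$ for all $v\in S$.

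The character $\omega$ is trivial on $G_q$. Let $\nu_q\in H^1(G_q,\mathbb F_p(\omega))$ be the unramified homomorphism with $\nu_q(\sigma_q)=1$. For $\eta\in H^1(G_q,\mathbb F_p)$, local class field theory shows that $\operatorname{inv}_q(\eta\cup\nu_q)\in\mathbb F_p$ vanishes exactly when $\eta$ is unramified. After multiplying each $\eta_q$ by a unit, we therefore have
$$\operatorname{inv}_q(\eta_I\cup\nu_q)=1\quad\text{whenever }q\in I.\tag{5}$$

**Step 5: proof of (iii).** Suppose that $\eta_I\cup\xi a=-df$ on $G_{S\cup I}$, for a row vector $\xi\in k^r$ and a cochain $f$. We must show that $\xi=0$. Put
$$z=f\cup b+\eta_I\cup\xi c .$$
Then $dz=df\cup b-\eta_I\cup\xi\,dc=0$. So $z$ is a row of $2$-cocycles on $G_{S\cup I}$ with values in $k(\omega)$.

For every $v\in S\cup I$ we can write $b=d\beta_v$ on $G_v$. For $v\in S$ this holds by the choice of $b$. For $q\in I$ the cocycle $b$ is unramified, and we take $\beta_q=b(\sigma_q)/(\theta(\sigma_q)^{-1}-1)$. On $G_v$ we then have
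$$z+d(f\cup\beta_v)=\eta_I\cup\xi\,(c-a\cup\beta_v).$$

For $v\in S$ the right side is zero, because $\eta_I$ vanishes on $G_v$. For $q\in I$, the cochain $c-a\cup\beta_q$ is an unramified cocycle. Its value at $\sigma_q$ is
$$c(\sigma_q)-a(\sigma_q)\,\theta(\sigma_q)^{-1}\beta_q=h(\sigma_q),$$
so it equals $h(\sigma_q)\nu_q$. By (5) and the reciprocity law,
$$0=\sum_{v\in S\cup I}\operatorname{inv}_v z=\xi\sum_{q\in I}h(\sigma_q).$$
Now (4) gives $\xi=0$. ∎

## 4. Divisibility for the twists

Let $\zeta$ be a primitive $p^n$-th root of unity, and put
$$\varpi=\zeta-1,\qquad R=\Lambda_0\otimes_{\mathbb Z_p}\mathbb Z_p[\zeta].$$
The ring $R$ is noetherian and local. It is free over $\Lambda_0$ with basis $1,\varpi,\dots,\varpi^{e-1}$, and $pR=\varpi^eR$.

For a finite $Q\subset\Pi$, let $\mathcal L_Q$ be the compositum of $\mathcal L$ and the fields cut out by the $\eta_q$ with $q\in Q$. It is admissible, since $p$ is odd. By Proposition 3(i) it is unramified outside $S\cup Q$, and its Galois group is $\mathcal G\times(\mathbb Z/p^n)^Q$.

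For $I\subset Q$ define a ring homomorphism
$$\phi_I:\Lambda(\mathcal L_Q)=\Lambda[(\mathbb Z/p^n)^Q]\to R$$
as follows. On $\Lambda$ it is the projection to $\Lambda_0$. It sends the generator $g_q$ of the $q$-th factor to $\zeta$ if $q\in I$, and to $1$ otherwise. It factors through $\Lambda(\mathcal L_I)$. Put
$$A_I=\phi_I\big(A_{S\cup I}(\mathcal L_I)\big),\qquad B_I=\phi_I\big(B_{S\cup I}(\mathcal L_I)\big).$$
In particular $A_\emptyset$ and $B_\emptyset$ are the images of $A$ and $B$ in $\Lambda_0$.

**Lemma 4.** *If $I$ is non-empty, then $\varpi^sB_I\in A_IR$.*

*Proof.* Put $\bar R=(R/\mathfrak nR)[1/T]=k[\varpi]/(\varpi^e)$. Let $M$ be the base change of $Z_{S\cup I}(\mathcal L_I)$ to $\bar R$ along $\phi_I$. Each $E_q$ is non-zero in $k$, so Lemma 1(c) gives
$$M/\varpi M=Z_{S\cup I}(\mathcal L)\otimes_\Lambda k=Z_S(\mathcal L)\otimes_\Lambda k\cong k^r.$$

We claim that $\varpi M=0$. If not, then $M$, being a direct sum of cyclic $\bar R$-modules, surjects onto $k[\varpi]/(\varpi^2)$. By Lemma 1(a), this surjection gives a cocycle $f_0+\varpi f_1$ on $G_{S\cup I}$ for the character $\theta\cdot(1+\varpi\eta_I)$. Here $f_0$ corresponds to a non-zero linear form on $Z_S(\mathcal L)\otimes k$, so it represents a non-zero class in $H^1(G_S,V)$. The coefficient of $\varpi$ in the cocycle identity reads
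$$df_1=-\eta_I\cup f_0 .$$
This contradicts Proposition 3(iii), and proves the claim.

Thus $M\cong(\bar R/\varpi)^r$. Comparing Fitting ideals gives $A_I\bar R=\varpi^r\bar R$. So for some $i\ge0$ and $x\in\mathfrak nR$,
$$T^i\varpi^r\equiv x\pmod{A_IR}.$$
Raise this congruence to the power $|P|$. The local ring $\mathbb F[P]$ has length $|P|$, so $x^{|P|}\in pR\subset\varpi^{s+1}R$. We obtain
$$y\varpi^s\in A_IR\quad\text{for some }y\in R\text{ with }y\equiv T^{i|P|}\pmod{\varpi R}.$$
Multiplication by $y$ is injective on $R/\varpi R=\mathbb F[P][[T]]$. Hence it is injective on every $R/\varpi^jR$, and so on $R[1/p]/R$.

By Lemma 1(d) for $\mathcal L_I$, we have $B_I=uA_I$ with $u\in R[1/p]$. Then $y\varpi^su\in B_IR\subset R$. Therefore $\varpi^su\in R$. ∎

## 5. Removing the twist

**Lemma 5.** *Let $\Delta$ be a finite abelian group and $N\ge1$. Every sufficiently large finite set $Q$ has the following property. For any elements $\delta_J\in\Delta$, indexed by the subsets $J\subset Q$ and zero for $|J|\ge N$, there is a non-empty $I\subset Q$ with $\sum_{J\subset I}\delta_J=\delta_\emptyset$.*

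*Proof.* Put $m=N!\,|\Delta|$, and colour each $J$ by $\delta_J$. Apply Ramsey's theorem [Ra] successively to the subsets of sizes $1,\dots,N-1$. If $Q$ is large enough, we obtain $I\subset Q$ of size $m$ such that, for $J\subset I$, the element $\delta_J$ depends only on $|J|$. For $1\le j<N$, the number of $j$-element subsets of $I$ is $\binom mj=\frac mj\binom{m-1}{j-1}$, which is divisible by $|\Delta|$. ∎

*Proof of Proposition 2.* Fix $N\ge1$. Write $R/\varpi^NR=\mathfrak o[[T]]$, where $\mathfrak o=W[\zeta][P]/(\varpi^N)$ is a finite local ring with residue field $\mathbb F$. Choose $t$ such that its maximal ideal $\mathfrak m$ satisfies $\mathfrak m^t=0$.

Let $Q\subset\Pi$ be finite. The $\Lambda(\mathcal L_Q)$-algebra $\mathfrak o((T))[(\mathbb Z/p^n)^Q]$ is local with residue field $k$. So each $E_q$ with $q\in Q$ is a unit in it, and we can form the pair
$$w=\Big(\prod_{q\in Q}E_q\Big)^{-1}\big(A_{S\cup Q}(\mathcal L_Q),\,B_{S\cup Q}(\mathcal L_Q)\big).$$
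Each $\phi_I$ with $I\subset Q$ induces a map from this algebra to $\mathfrak o((T))$. By Lemma 1(c), the Euler factors at $Q\setminus I$ cancel:
$$\phi_I(w)=\Big(\prod_{q\in I}\phi_I(E_q)\Big)^{-1}(\varepsilon_IA_I,\,B_I),\qquad\varepsilon_I\in R^\times.\tag{6}$$

By Proposition 3(ii), $\phi_I(E_q)$ is a unit multiple of $T^\ell-x$ for some $x\in\mathfrak m[[T]]$. It therefore divides $T^{\ell t}-x^t=T^{\ell t}$ in $\mathfrak o[[T]]$. Hence
$$\phi_I(w)\in T^{-\ell t|I|}\,\mathfrak o[[T]]^2.\tag{7}$$

Now write $w$ as a polynomial in the elements $g_q-1$, with coefficients in $\mathfrak o((T))^2$. For $J\subset Q$, take the sum of the terms that involve exactly the variables indexed by $J$, and let $w_J$ be its value when these variables are set equal to $\varpi$. Then
$$\phi_I(w)=\sum_{J\subset I}w_J,\qquad\text{and so}\qquad w_J=\sum_{I\subset J}(-1)^{|J\setminus I|}\phi_I(w).$$
If $|J|\ge N$, then $w_J=0$, because $w_J$ is divisible by $\varpi^{|J|}$. If $|J|<N$, the second formula and (7) give $w_J\in T^{-\ell tN}\mathfrak o[[T]]^2$. So every $w_J$ has a class in the finite group
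$$\Delta=\big(T^{-\ell tN}\mathfrak o[[T]]\big/T^N\mathfrak o[[T]]\big)^2,$$
and *this group does not depend on $Q$*.

Since $\Pi$ is infinite, we may take $Q$ large enough for Lemma 5. We obtain a non-empty $I\subset Q$ with
$$\phi_I(w)\equiv\phi_\emptyset(w)=(\varepsilon_\emptyset A_\emptyset,\,B_\emptyset)\pmod{T^N\mathfrak o[[T]]^2}.$$
By (6) and Lemma 4, the pair $\phi_I(w)=(\alpha,\beta)$ satisfies $\varpi^s\beta\in\alpha\,\mathfrak o[[T]]$. Therefore
$$\varpi^sB_\emptyset\in A_\emptyset R+\varpi^NR+T^NR.$$

This holds for every $N$, with $R$ and $s$ fixed. By Krull's intersection theorem, $\varpi^sB_\emptyset\in A_\emptyset R$. Both $A_\emptyset$ and $B_\emptyset$ lie in $\Lambda_0$. Since $s<e$, the element $\varpi^s$ belongs to the $\Lambda_0$-basis $1,\varpi,\dots,\varpi^{e-1}$ of $R$. Comparing coefficients of $\varpi^s$ gives $B_\emptyset\in A_\emptyset\Lambda_0$.

The local factor $\Lambda_0$ was arbitrary, so $B\in A\Lambda$. This proves Proposition 2, and with it the Theorem. ∎
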